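# Uncomputability of the Optimal Sum Rate in the Körner–Marton Problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X,Y$ be correlated memoryless sources over the field $\mathbb F_{2^k}$. They are encoded separately, and a receiver wishes to compute $X+Y$ losslessly. The least sum rate for a general joint distribution has been unknown since the work of Körner and Marton. We show that no algorithm, given $k$ and the distribution, can compute this rate to within any fixed number of bits, even if the distribution is strictly positive. Consequently the problem has no single-letter or finite-letter solution with computably bounded auxiliary alphabets.

The proof constructs sources for which every nearly optimal code, linear or not, contains a repetition code laid out along a finite graph. The distribution can be chosen so as to forbid any given finite list of subgraphs. Uncomputability then follows from the undecidability theorem behind the refutation of the Aldous–Lyons conjecture.

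## I. Introduction

Körner and Marton [1] asked how many bits two separate encoders must send for a receiver to recover the modulo-two sum $Z$ of their sources. Slepian–Wolf (SW) coding [2] recovers both sources, at sum rate $H(X,Y)$. Körner and Marton let both encoders apply the same parity-check matrix, which achieves $2H(Z)$, and proved this optimal for symmetric sources. Lalitha et al. [3] extended the problem to several sources over a finite field and several linear combinations. They gave three linear schemes, along with classes of distributions on which these are optimal.

For a general distribution, the optimal sum rate has remained unknown even for two sources and one linear combination. In this paper we show that this case has no computable answer.

### A. System Model

The pair $(X,Y)$ has distribution $P$ on $\mathbb F_{2^k}\times\mathbb F_{2^k}$, and $Z=X+Y$. Only addition is used, so we identify the field with $\mathbb F_2^k$. Logarithms are binary, and $h$ is the binary entropy function.

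*Encoders*: The messages $M_1$ and $M_2$ are arbitrary functions of the i.i.d. blocks $X^n$ and $Y^n$ respectively.

*Receiver*: The receiver estimates $Z^n$ from $(M_1,M_2)$.

*Achievability*: $R(P)$ is the infimum of the sum rates at which the block error probability can be made to vanish. It satisfies
$$R(P)=\inf_{n,U,V}\ \frac1n\big[H(U,V)+2H(Z^n|U,V)\big],\tag{1}$$
where $U$ is a function of $X^n$ and $V$ of $Y^n$. Achievability is the Ahlswede–Han scheme [4] applied to blocks: $U,V$ are sent by SW coding, and then $Z^n$ by Körner–Marton coding. The converse is Fano's inequality with $U=M_1$, $V=M_2$.

### B. Our Work

**Theorem 1.** There is an algorithm that takes a Turing machine and a positive integer $K$, and outputs an integer $k$, a strictly positive rational distribution $P$ on $\mathbb F_{2^k}\times\mathbb F_{2^k}$, and a rational number $R_0$, such that

1. if the machine halts, then $R(P)\le R_0$;
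2. if it does not halt, then $R(P)\ge R_0+K$.

By a *finite-letter formula* we mean a minimum over joint distributions of finitely many source letters and auxiliary variables. The objective is a maximum of finitely many rational linear combinations of entropies. The constraints are finitely many equations or weak inequalities between such combinations. The formula and the alphabet sizes must be computable from $P$.

**Corollary 2.** No algorithm, given $P$, lists lower bounds converging to $R(P)$. No finite-letter formula equals $R(P)$ for all $P$.

The alphabets in Theorem 1 are large, and the theorem does not decide the binary case. The following example shows the codes on which the proof rests.

**Example 1.** The encoders hold independent uniform bit pairs $(x_a,x_b)$ and $(y_a,y_b)$. The receiver wants both sums and has the following side information.

- With probability $p$ it is told $x_a+y_a$, and we call $a$ *live*. Otherwise it is told $y_a$.
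- Independently, with probability $q$ it is told $x_b+y_b$, and $b$ is live. Otherwise it is told $x_b$.

Let the encoders convey $x_a+x_b$ and $y_a+y_b$. If $a$ or $b$ is not live, the receiver can solve for all four bits. If both are live, it knows both sums while one bit stays undisclosed. This saves $pq$ bits over SW coding. The saving is the same if bit $a$ of letter $i$ is joined to bit $b$ of letter $\sigma(i)$, for any permutation $\sigma$.

The proof has three parts.

*Side information*: We share the side information between the two encoders in such a way that neither learns it. This turns a problem like Example 1 into an ordinary Körner–Marton problem.

*Rigidity*: We show that a code with nearly the saving of Example 1 must join bits in pairs, along a fixed matching. The difficulty is that the encoders are nonlinear and may adapt to their shares. We overcome it by running one copy of the second encoder against two coupled copies of the first.

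*Tests*: We add rare forms of side information under which decoding fails if the matching contains a forbidden subgraph.

### C. Other Related Work

Han and Kobayashi [5] determined the functions of two sources for which SW coding is optimal under every positive distribution. For the binary sum, SW coding is optimal when $H(Z)\ge\min(H(X),H(Y))$ [6]. Nair and Wang [7] gave lower bounds that settle further cases. Tsujino and Watanabe [8] recently proved that the condition of [6] is also necessary. Their scheme uses repetition codes, as ours does. Sun [9] studies three encoders with linearly dependent sources.

Undecidability is known for network coding [10], for entropic representability of matroids [11], and for membership in the closed entropic cone [12]. Those are exact decision problems in which the number of variables grows with the instance. Here there are two encoders and one receiver, the function is addition, and even approximation is impossible.

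Our source of undecidability is the work of Bowen, Chapman, Lubotzky and Vidick [13], [14], which builds on $\mathsf{MIP}^*=\mathsf{RE}$ [15]. Lemma 4 uses the standard entropy argument for random access codes [16], in the form of Shearer's inequality [17]. Lemma 11 is a variant of the Friedgut–Kalai–Naor theorem [18].

Section II states the undecidable problem. Section III constructs the source and its repetition codes. Section IV gives the structure theorem for arbitrary codes, and Section V proves Theorem 1. The longer proofs are in the appendices.

## II. Schreier Graphs and Patterns

A *Schreier graph* on $[n]$ is a list of permutations $\sigma_1,\dots,\sigma_r$. It has an edge labelled $g$ from $i$ to $\sigma_g(i)$. A *pattern* is a finite connected directed graph with edge labels in $[r]$, in which each vertex has at most one incoming and one outgoing edge of each label. A *copy* of a pattern is an injective map on its vertices that preserves labelled edges.

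**Theorem 3** (from [13], [14]). From a Turing machine one can compute $r\ge1$, a finite set $\mathcal P$ of patterns, and a rational $\delta>0$ with the following properties.

1. If the machine halts, there are Schreier graphs in which the fraction of vertices lying in copies of members of $\mathcal P$ is arbitrarily small.
2. Otherwise this fraction is at least $\delta$ in every Schreier graph.

*Proof:* A *subgroup test* is a distribution on finitely many challenges. Each challenge accepts or rejects a subgroup of the free group according to which of finitely many given words it contains. The *sofic value* is the supremum, over finite Schreier graphs, of the probability that the stabilizer of a uniform vertex passes a random challenge. The reduction of [13], combined with [14, Theorem 1.1], computes a test and a rational $\delta>0$. The sofic value is $1$ if the machine halts, and at most $1-\delta$ otherwise.

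The *trace* of a vertex is the rooted graph formed by the paths from it that spell the words of the test. It determines which of these words fix the vertex. Let $\mathcal P$ consist of the finitely many possible traces rejected by some challenge of positive probability. A vertex is rejected by some such challenge exactly when it is the root of a copy of a member of $\mathcal P$. Since patterns have bounded size, both claims follow. ∎

From now on $r$ and $\mathcal P$ are fixed. The letters $C,c$ denote positive constants computable from them, which may change between occurrences. The source will depend on a parameter $\lambda$, a negative power of two below a computable threshold. We write $\varepsilon$ for any quantity bounded by $C\lambda^c$. None of these constants depends on the block length or on the code.

## III. The Source and Its Repetition Codes

### A. Ports and States

We first convert patterns into bipartite multigraphs. Every edge will have a left type and a right type in $\{0,\dots,r\}$.

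Given a member of $\mathcal P$, replace each vertex by a left and a right vertex, joined by an edge of type $0$ at both ends. Replace each edge $v\to v'$ labelled $g$ by an edge from left $v$ to right $v'$, of type $g$ at both ends. Let $\mathcal Q$ consist of these graphs, together with all single edges whose two types differ. Write $|Q|$ for the number of vertices of $Q\in\mathcal Q$, and let $L$ be a common multiple of these numbers.

Give all edges of all members of $\mathcal Q$ distinct integer weights $w(e)\ge3$. Let $D$ be the largest weight, and put $d=(r+1)D$.

Each source letter has a left *side* and a right side. A side has $d$ *ports*, divided into $r+1$ *bundles* of size $D$, one for each type. A *mark* of a vertex $v$ of $Q$ is a vector in $\mathbb F_2^d$ formed as follows. For each edge $e$ at $v$, it has exactly $w(e)$ ones in the bundle whose type is that of $e$ at $v$. It is zero elsewhere. Put
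$$p=\lambda^{4L},\qquad q=\frac1{8d},\qquad \tau=\frac p\lambda,\qquad \ell=(p\lambda)^{-2}.$$

Each side independently receives a *state*, which specifies a subspace of $\mathbb F_2^d\times\mathbb F_2^d$. The probabilities below apply to each choice of ports or mark.

| Side | State | Subspace | Probability |
|---|---|---|---|
| left | live at port $i$ | $\langle(e_i,e_i)\rangle$ | $p$ |
| left | pair test, $i\ne j$ in one bundle | $0\times\langle e_i+e_j\rangle$ | $\lambda^{3L}$ |
| left | open | $\mathbb F_2^d\times0$ | the remainder |
| right | live at port $i$ | $\langle(e_i,e_i)\rangle$ | $q$ |
| right | unit test | $0\times\langle e_i\rangle$ | $2q$ |
| right | cross test, $i,j$ in different bundles | $0\times\langle e_i+e_j\rangle$ | $q^2$ |
| right | full test | $0\times\mathbb F_2^d$ | $\tau$ |
| right | null | $0$ | the remainder |
| either | pattern test, $v$ a mark of a vertex of $Q$ on that side | $0\times\langle v\rangle$ | $\lambda^{3L/\lvert Q\rvert}$ |

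Each left test has probability at most $\lambda^3$. Hence a left side is open with probability at least $1-C\lambda^3$.

### B. The Joint Distribution

Let $s$ be the pair of states of a letter, and $\Lambda_s$ the direct sum of their subspaces. Let $x,y\in\mathbb F_2^{2d}$ be uniform, with $x,y,s$ independent. The side information is
$$\Theta=\big(s,\ (x,y)+\Lambda_s\big).$$
Identify its possible values with elements of a binary vector space.

Let $T=(T_1,\dots,T_\ell)$ be a table of uniform elements of that space, and $\iota$ a uniform index in $[\ell]$, written as a binary vector. All of these are independent of one another and of $(x,y,s)$. Put
$$S=(\iota,\ \Theta+T_\iota),\qquad X=(x,T,0),\qquad Y=(y,0,S).$$
Call this distribution $P_\lambda$. The sum $Z=(x+y,T,S)$ determines $\Theta$. On the other hand, each of $T$ and $S$ by itself is independent of $(x,y,s)$.

Henceforth $x,y,s,T,S$ denote blocks of $n$ letters. We use the following notation.

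- $\mathcal A$ and $\mathcal B$ are the sets of left and right ports of the block. Each has size $N=dn$.
- $E\subseteq\mathcal A$ and $F\subseteq\mathcal B$ are the live ports, and $\Omega\subseteq\mathcal A$ is the set of ports on open sides.
- $\Phi_s=\{b:(0,b)\in\Lambda_s\}$ is the space contributed by the tests.
- For a set $B$ of ports, $y_B$ is the restriction of $y$ to $B$, and $y_{-B}$ is its restriction to all other ports.

A random set used in an entropy is always among the conditioning variables.

**Lemma 4.** If $J$ is a function of $(x,T,s)$, then $I(J;y,S|s)\le H(J)/\ell$.

*Proof:* We have $I(J;y|s)=0$. Since $S$ is independent of $(x,y,s)$,
$$I(J;S|y,s)\le I(J;S|x,y,s)=I(J;T_\iota|\iota,x,y,s).$$
The table entries are independent, and each is selected with probability $1/\ell$. By Shearer's inequality, the last term is at most $I(J;T|x,y,s)/\ell$. ∎

### C. Sum Rate of Repetition Codes

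**Theorem 5.** In case 1 of Theorem 3,
$$R(P_\lambda)\le H(X,Y)-pqd+Cp\lambda^2.$$

*Proof:* See Appendix A. ∎

## IV. A Structure Theorem for Nearly Optimal Codes

Write $\xi=p\lambda n$ and $\mathcal I=(M_1,M_2,Z^n)$.

**Theorem 6.** Suppose that a code of length $n$ for $P_\lambda$ satisfies
$$H(Z^n|M_1,M_2)\le\xi,\qquad H(X^n,Y^n|\mathcal I)\ge(1-\lambda)pqN.\tag{2}$$
Then there is a Schreier graph on $[n]$ in which at most $\varepsilon n$ vertices lie in copies of members of $\mathcal P$.

We fix such a code for the rest of this section. Note that $\mathcal I$ determines $s$ and $x+y$, as well as $x$ and $y$ outside $E\cup F$.

### A. Consequences of Decodability

Let $G\subseteq\mathcal B$ be a random set independent of $(y,S)$. Call it *safe* if its law is a mixture of laws of the following kind. The letters are independent. Within a letter, $G$ equals any given single port with probability at most $2q$, and has two or more ports with probability at most $\tau$.

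**Lemma 7.**

1. $H(x|M_1,T,\Omega,x_{-\Omega})\le\xi$ and $H(y|M_2,S,s,y+\Phi_s)\le\xi$.
2. $H(y_G|M_2,S,G,y_{-G})\le\xi$ for every safe $G$.
3. $H(x_E|\mathcal I,x_F)\le\xi$ and $H(x_E|\mathcal I)\ge(1-\lambda)pqN-\xi$.

For a left port $t$ and fixed sets $A\subseteq\mathcal A$, $B\subseteq\mathcal B$, define
$$\varphi_t(A,B)=H\big(x_t\,\big|\,M_1,T,x_{-(A\cup B\cup\{t\})}\big).$$
This is increasing in $A$ and $B$. Let $E_t$ be $E$ with the letter of $t$ removed, and put $f_t(B)=\mathbb E\,\varphi_t(E_t,B)$.

**Lemma 8.** For every fixed $B\subseteq\mathcal B$,
$$\sum_t f_t(B)\le(1+C\lambda^3)(|B|+\xi).\tag{3}$$
Moreover,
$$\sum_t\mathbb Ef_t(F)\ge qN-C\lambda N,\qquad \sum_t\mathbb E\,|\varphi_t(E_t,F)-f_t(F)|\le C\lambda N,\tag{4}$$
$$\mathbb E\sum_{t\in E}\varphi_t(E_t,F)-H(x_E|\mathcal I)\le C\lambda pN.\tag{5}$$

*Proof of Lemmas 7 and 8:* See Appendix B. ∎

### B. Two Coupled Experiments

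Let $\Sigma$ be independent of $(y,S)$ and contain two state sequences $s^1,s^2$. Each has the law of $s$, and they have the same left states. Given $(y,S,\Sigma)$, draw $(x^j,T^j)$ independently for $j=1,2$, from the law of $(x,T)$ given $(y,S,s^j)$.

This produces two experiments, each with the true distribution, which share $y,S,M_2$ and $E$. Given $s^j$, experiment $j$ is independent of $\Sigma$. Superscripts refer to the experiment, and we put
$$G=F^1\cup F^2,\qquad F_0=F^1\cap F^2.$$

**Lemma 9.** Let $G$ be safe. Let $\mathcal K$ be a random variable that determines $\Sigma$, a set $O\subseteq E$, and $y_{\mathcal A\setminus O}$. Suppose that $H(y_O|\mathcal K)\le a'$ and $H(y_O|\mathcal I^j,\mathcal K)\ge a$ for $j=1,2$. Then
$$2a-a'-2\xi\ \le\ H\big(y_O\,\big|\,\mathcal I^1,\mathcal K,y_{F^1\setminus F_0}\big)\ \le\ \mathbb E\sum_{t\in E}\varphi_t(E_t,F_0).$$

The next lemma says that a left port is rarely uncertain in both experiments when $F_0$ is small.

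**Lemma 10.** Suppose that $G$ is safe, $F_0$ is independent of $E$, and $\mathbb E|F_0|\le\lambda^{1/2}N$. Then
$$\sum_t\mathbb E\big[f_t(F^1)f_t(F^2)\,\big|\,t\in E\big]\le\varepsilon N.$$

*Proof of Lemmas 9 and 10:* See Appendix C. ∎

### C. Identifying the Matching

Encode a set with at most one right port per letter as an element of $\{0,\dots,d\}^n$, where $0$ means no port. In the *disjoint coupling* $(\omega,\omega')$ the letters are independent. A letter takes each value $(i,0)$ and $(0,i)$, $i\ge1$, with probability $q$. Otherwise it is $(0,0)$.

**Lemma 11.** Let $f:\{0,\dots,d\}^n\to[0,1]$. Suppose that $\mathbb Ef(\omega)f(\omega')\le\gamma$, and that $f(\omega)+f(\omega')$ is within squared $L^2$ distance $\gamma$ of a function of $\omega+\omega'$. Then $\|f-\mathbb E[f|\omega_j]\|_2\le C\gamma^{1/12}$ for some $j$.

**Lemma 12.** There is a fixed map $u:\mathcal A\to\mathcal B$ such that
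$$\mathbb E\sum_{t\in E:\ u(t)\notin F}\varphi_t(E_t,F)\le\varepsilon pN.$$

*Proof of Lemmas 11 and 12:* See Appendix D. ∎

We next show that the second encoder leaves the bits at $t$ and $u(t)$ free to flip together. Let $\kappa$ be the largest total edge weight of a member of $\mathcal Q$.

**Lemma 13.** There are a set $B$ of at most $6pN$ ports, and a set of at least $(1-\varepsilon)N$ left ports, called *sound*, with the following properties. The map $u$ is injective on the sound ports. Every sound $t$ satisfies $t,u(t)\notin B$ and
$$H\big(y_{u(t)}\,\big|\,M_2,S,\ y_{-(B\cup\{t,u(t)\})},\ y_t+y_{u(t)}\big)\ge1-\frac1{2\kappa}.\tag{6}$$

*Proof:* See Appendix E. ∎

Theorem 6 is deduced from Lemma 13 in Appendix F.

## V. Uncomputability of the Sum Rate

*Proof of Theorem 1:* Compute $r,\mathcal P,\delta$ by Theorem 3. Choose $\lambda$ so that the bound $\varepsilon$ in Theorem 6 is less than $\delta$, and the error term in Theorem 5 is at most $\lambda pqd/2$. If the machine halts, then
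$$R(P_\lambda)\le H(X,Y)-(1-\lambda/2)pqd.$$

Suppose it does not halt. Every code satisfies
$$H(X^n,Y^n|\mathcal I)\ge nH(X,Y)-H(M_1,M_2)-H(Z^n|M_1,M_2).$$
By Fano's inequality, reliable codes of sum rate below $H(X,Y)-(1-\lambda)pqd$ would satisfy (2) for large $n$. Theorem 6 would then contradict Theorem 3. Hence
$$R(P_\lambda)\ge H(X,Y)-(1-\lambda)pqd.$$
The two cases are therefore separated by a computable positive gap.

To make the distribution positive, mix it with the uniform distribution at a rational rate $\eta\le1/2$. The bracket in (1) equals $2H(U,V,Z^n)-H(U,V)$. Couple the two sources letter by letter. Each of these entropies then changes by at most $n(h(\eta)+2k\eta)$. Thus $R$ changes by at most $3(h(\eta)+2k\eta)$, and a computable choice of $\eta$ preserves half the gap.

Finally, grouping $m$ letters into one gives a source on $\mathbb F_2^{km}$ whose optimal sum rate is $m$ times as large. Choose $m$ so that the gap exceeds $K+1$, and compute $R_0$ by approximating the joint entropy. ∎

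*Proof of Corollary 2:* Formula (1) lists computable upper bounds converging to $R(P)$. Converging lower bounds would therefore make $R(P)$ computable, contrary to Theorem 1.

A finite-letter formula would supply such lower bounds. Minimize over a grid of distributions, relaxing the constraints and lowering the objective by the modulus of continuity of entropy. By compactness, these bounds converge to the minimum as the grid is refined. ∎

**Remark 1.** No block length computable from $P$ brings (1) within one bit of $R(P)$ for all $P$.

**Remark 2.** The functions $U,V$ in Appendix A are $\mathbb F_2$-linear, and SW coding can also be done linearly [19]. Theorem 1 therefore holds as well for the best sum rate of $\mathbb F_2$-linear encoders.

## Appendix A: Proof of Theorem 5

Take a Schreier graph on $[n]$ with at most $p\lambda^2n$ vertices in copies, and let $\sigma_0$ be the identity. Draw an edge of type $g$ from the left side of letter $i$ to the right side of letter $\sigma_g(i)$. Along this edge, join corresponding ports of the two bundles of type $g$.

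Let $\mathcal C$ be the space of vectors that agree on joined ports. In (1), take
$$U=(x+\mathcal C,\,T),\qquad V=(y+\mathcal C,\,S).$$
Given $U,V$, the pair $(x,y)$ is uniform on a coset of $(\mathcal C\times\mathcal C)\cap\Lambda_s$.

Let $(a,b)$ belong to this space, and suppose $a=1$ on a joined pair. Its right port must be live, so $b=1$ on the pair as well. Its left port then has $a=b=1$, so it too is live. The space is therefore the direct sum of $0\times(\mathcal C\cap\Phi_s)$ and one diagonal vector for each pair with both ports live.

With $\mu=\mathbb E\dim(\mathcal C\cap\Phi_s)$, we obtain
$$H(U,V)=nH(X,Y)-pqN-\mu,\qquad H(Z^n|U,V)=\mu.$$
It remains to prove that $\mu\le Cp\lambda^2n$.

The dimension is at most $d$ times the number of left sides on which some $b\in\mathcal C\cap\Phi_s$ is nonzero. Let $v$ be such a side. Consider the graph of edges on which $b$ is nonzero, and let $\Gamma$ be the component of $v$. Choose a connected subgraph $\Gamma'\ni v$ with $\min(|\Gamma|,2L)$ vertices. For a given $v$, there are at most $C$ possibilities for $\Gamma'$.

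If $\Gamma'$ contains a full test, then $v$ is in a test state and a nearby side is in a full test. This has probability at most $C\lambda^3\tau=Cp\lambda^2$.

Otherwise $\Gamma'$ contains no pair test, because only a full test accepts a vector of weight two within a bundle. All its sides are then in pattern tests. The weights are distinct, so these tests come from a single $Q\in\mathcal Q$. There are two possibilities.

- If $|\Gamma'|\ge2|Q|$, the probability is at most $C\lambda^{6L}\le Cp\lambda^2$.
- If $|\Gamma'|<2|Q|$, then $\Gamma'$ contains every vertex of $\Gamma$. The states define a covering map from $\Gamma$ onto $Q$, which must have degree one. Our edges have equal types at their two ends, so $Q$ comes from a member of $\mathcal P$. The letter of $v$ then lies in a copy of that member.

Summing over $v$ gives the required bound. ∎

## Appendix B: Proofs of Lemmas 7 and 8

*Proof of Lemma 7:* By (2), both $H(x|M_1,Y^n)$ and $H(y|M_2,X^n)$ are at most $\xi$.

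The side information depends on $x$ only through $x_{-\Omega}$. Hence $Y^n$ is conditionally independent of $x$ given $(T,s,x_{-\Omega})$. As $s$ is independent of $(x,T)$, this gives the first inequality of part 1.

Similarly, the side information depends on $y$ only through $y+\Phi_s$. Given $(x,y,s,S)$, each table is uniform subject to the value of its selected entry. Hence $X^n$ is conditionally independent of $y$ given $(S,s,y+\Phi_s)$. This gives the second inequality.

Using the unit and full tests, a safe $G$ can be coupled with a state sequence $s'$, independent of $(y,S)$, so that $\mathbb F_2^G\subseteq\Phi_{s'}$. Part 2 follows.

Likewise, $E$ can be coupled to lie inside a copy of $\Omega$. Thus $H(x_E|M_1,T,E,x_{-E})\le\xi$, which gives the first claim of part 3. Finally, $F$ is safe, so $H(y_F|\mathcal I,y_E)\le\xi$. The second claim now follows from (2). ∎

*Proof of Lemma 8:* By Lemma 7,
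$$H\big(x_\Omega\,\big|\,M_1,T,\Omega,x_{-(\Omega\cup B)}\big)\le|B|+\xi.$$
Give the letters independent uniform times in $[0,1]$, and expand the left side by the chain rule in order of time. Let $\pi\ge1-C\lambda^3$ be the probability that a left side is open, and let $E'$ be an independent copy of $E$.

Suppose the letter of $t$ is open and has time $z$. The term for $t$ is at least $\varphi_t(A,B)$, where $A$ consists of the later open sides. Each other left side lies in $A$ independently, with probability $\pi(1-z)$. When this is at least $2dp$, we can couple so that $A\supseteq E_t\cup E'_t$. Integrating over $z$ gives
$$(\pi-2dp)\sum_t\mathbb E\,\varphi_t(E_t\cup E'_t,B)\le|B|+\xi.\tag{7}$$
This implies (3).

Next, subadditivity of entropy gives
$$H(x_E|\mathcal I)\le\mathbb E\sum_{t\in E}\varphi_t(E_t,F)=p\sum_t\mathbb Ef_t(F).$$
Together with Lemma 7 and (3), this proves (5) and the first part of (4).

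Comparing that lower bound with (7), we see that replacing $E_t$ by $E_t\cup E_t'$ increases $\sum_t\mathbb E\varphi_t(E_t,F)$ by at most $C\lambda N$. By monotonicity,
$$\sum_t\mathbb E\,|\varphi_t(E_t,F)-\varphi_t(E'_t,F)|\le C\lambda N.$$
Averaging over $E'$ proves the second part of (4). ∎

## Appendix C: Proofs of Lemmas 9 and 10

*Proof of Lemma 9:* For a set $B\subseteq\mathcal B$ determined by $\Sigma$, let
$$\Psi(B)=H(y_B|M_2,S,\mathcal K,y_{\mathcal B\setminus B}).$$
Safety gives $\Psi(G)\le a'+\xi$. Part 3 of Lemma 7 gives
$$\Psi(F^2)\ge H(y_{F^2}|\mathcal I^2,\mathcal K)\ge a-\xi.$$
Since $G\setminus F^2=F^1\setminus F_0$, the chain rule yields
$$H(y_{F^1\setminus F_0}|\mathcal I^1,\mathcal K)\le H(y_{G\setminus F^2}|M_2,S,\mathcal K,y_{\mathcal B\setminus G})=\Psi(G)-\Psi(F^2)\le a'-a+2\xi.$$
Subtracting this from $H(y_O|\mathcal I^1,\mathcal K)\ge a$ proves the lower bound.

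For the upper bound, note that the conditioning determines $x^1+y$, $M_1^1$, $T^1$ and $x^1_{-(E\cup F_0)}$. Also, $\Sigma$ is independent of $(x^1,T^1)$. Subadditivity completes the proof. ∎

*Proof of Lemma 10:* Put $\alpha=\lambda^{1/24}$ and $\beta=\alpha^4$. In either experiment, for $t\in E$, let $\rho_t$ be the smaller of the two posterior probabilities of $x_t$ given $(M_1,T,s,x_{-(E\cup F)})$. Then
$$\mathbb E[h(\rho_t)|s]=\varphi_t(E_t,F).$$
Let $J=\{t\in E:\rho_t\ge2\alpha\}$, which is a function of $(x,T,s)$. Put $O=J^1\cap J^2$.

Let $W$ be $y_O$ plus independent Bernoulli$(\beta)$ noise, and take
$$\mathcal K=(\Sigma,J^1,J^2,W,y_{\mathcal A\setminus O}).$$
Then $H(y_O|\mathcal K)\le h(\beta)\,\mathbb E|O|$. We will show that $O$ is small by applying Lemma 9.

*Step 1: A lower bound on the uncertainty in $O$.* Work in experiment 1, omitting its superscript; experiment 2 is symmetric. Put $\mathcal G=(\mathcal I,\Sigma,J^2)$. The set $J^2$ is conditionally independent of experiment 1 given $(y,S,\Sigma)$. By Lemma 4,
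$$H(x_E|\mathcal G)\ge H(x_E|\mathcal I)-N/\ell.$$
Let $\tilde\rho_t$ be the smaller posterior probability of $x_t$ given $\mathcal G$. By (5), there is $\Delta\le C\lambda pN$ such that
$$H(x_E|\mathcal G)\le\mathbb E\sum_{t\in E}h(\tilde\rho_t)\le\mathbb E\sum_{t\in E}h(\rho_t)\le H(x_E|\mathcal G)+\Delta.\tag{8}$$
The difference of the two middle terms is a sum of expected divergences between posteriors. By Pinsker's inequality, the expected number of $t\in O$ with $\tilde\rho_t<\alpha$ is at most $\Delta/\alpha^2$.

Given $\mathcal G$, observing $\mathcal K$ amounts to observing $x_{E\setminus O}$ and a noisy copy $W'$ of $x_O$. Write $*$ for binary convolution. Then
$$\begin{aligned}H(y_O|\mathcal I,\mathcal K)&=H(x_E|\mathcal G)+h(\beta)\,\mathbb E|O|-H(x_{E\setminus O},W'|\mathcal G)\\&\ge\mathbb E\sum_{t\in O}\big[h(\beta)+h(\tilde\rho_t)-h(\tilde\rho_t*\beta)\big]-\Delta,\end{aligned}$$
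by subadditivity and (8). Each bracket is nonnegative. When $\tilde\rho_t\ge\alpha$, concavity gives
$$h(\tilde\rho_t*\beta)-h(\tilde\rho_t)\le\beta\log(1/\alpha)\le h(\beta)/4.$$
Consequently
$$H(y_O|\mathcal I,\mathcal K)\ge\tfrac34h(\beta)\,\mathbb E|O|-2\Delta/\alpha^2.$$

*Step 2: The set $O$ is small.* Since $F_0$ is independent of $E$, (3) bounds the last expression in Lemma 9 by $C\lambda^{1/2}pN$. That lemma therefore gives
$$\tfrac12h(\beta)\,\mathbb E|O|\le C\alpha^{-2}\lambda^{1/2}pN.$$
As $h(\beta)\ge\alpha^4$, we obtain $\mathbb E|O|\le C\lambda^{1/4}pN$.

*Step 3: The two experiments are nearly independent.* Apply Lemma 4 to the indicator of $t\in J^2$. Given $\Sigma$, its mutual information with the indicator of $t\in J^1$ is at most $1/\ell$. Pinsker's inequality gives
$$\mathbb E|O|\ge\mathbb E\sum_{t\in E}\Pr(t\in J^1|\Sigma)\Pr(t\in J^2|\Sigma)-N/\sqrt\ell.$$
Here $N/\sqrt\ell=\lambda pN$. For $t\in E$ we also have $\Pr(t\in J^j|\Sigma)\ge\varphi_t(E_t,F^j)-h(2\alpha)$. Therefore
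$$\mathbb E\sum_{t\in E}\varphi_t(E_t,F^1)\,\varphi_t(E_t,F^2)\le\varepsilon pN.$$
Conditioned on $t\in E$, each pair $(E_t,F^j)$ retains its law. Dividing by $p$ and using (4) to replace $\varphi_t$ by $f_t$ proves the lemma. ∎

## Appendix D: Proofs of Lemmas 11 and 12

*Proof of Lemma 11:* We may assume $\gamma\le1$. First consider a single letter and a mean-zero function $g$. Direct calculation gives
$$\mathbb E[g(\omega')|\omega]=g(0)\chi(\omega),$$
where $\chi(i)=1$ for $i\ge1$ and $\chi(0)=-dq/(1-dq)=-1/7$. On mean-zero functions, this self-adjoint operator has eigenvalues $0$ and $-1/7$. Also,
$$\mathbb E[g(\omega)|\omega+\omega']=\tfrac12\big(g(\omega)+g(\omega')\big),$$
whose squared norm is consequently at most $\|g\|_2^2/2$.

Now write the orthogonal Hoeffding decomposition as $f=f_{\le1}+f_{\ge2}$. Here $f_{\le1}=\mathbb Ef+\sum_jg_j(\omega_j)$, with each $g_j$ of mean zero. The sum $f_{\le1}(\omega)+f_{\le1}(\omega')$ is a function of $\omega+\omega'$.

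Tensoring the one-letter operators, $f_{\ge2}(\omega)+f_{\ge2}(\omega')$ has squared norm at least $2(1-1/49)\|f_{\ge2}\|_2^2$. Its projection on functions of $\omega+\omega'$ has squared norm at most $4\cdot2^{-2}\|f_{\ge2}\|_2^2$. The hypothesis thus gives $\|f_{\ge2}\|_2^2\le2\gamma$.

It follows that $\Pi=f_{\le1}(\omega)f_{\le1}(\omega')$ satisfies $\|\Pi\|_1\le C\gamma^{1/2}$. Put $v_j=\|g_j\|_2^2$. Then $\sum_jv_j\le1$ and $|g_j|^2\le v_j/q$, so Hoeffding's inequality gives $\|f_{\le1}\|_8\le C$. Hence
$$\|\Pi\|_2\le\|\Pi\|_1^{1/3}\|\Pi\|_4^{2/3}\le C\gamma^{1/6}.$$
Decompose $\Pi$ with respect to the independent pairs $(\omega_j,\omega_j')$. Its component on two letters $i\ne j$ is
$$g_i(\omega_i)g_j(\omega_j')+g_j(\omega_j)g_i(\omega_i').$$
This has squared norm at least $2v_iv_j$, since the one-letter operator is negative semidefinite on mean-zero functions. Thus
$$\Big(\sum_jv_j-\max_jv_j\Big)^2\le2\sum_{i<j}v_iv_j\le C\gamma^{1/3}.$$
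Choosing $j$ with the largest $v_j$ proves the lemma. ∎

*Proof of Lemma 12:* The proof has two steps.

*Step 1: Each left port depends on one letter.* Give $(F^1,F^2)$ the disjoint coupling, independently of $E$. Then $G$ is safe and $F_0$ is empty, so Lemma 10 gives
$$\sum_t\mathbb Ef_t(F^1)f_t(F^2)\le\varepsilon N.$$
Put $b_t=f_t(G)-f_t(F^1)-f_t(F^2)$. By (3) and (4), $\sum_t\mathbb Eb_t\le C\lambda N$. By monotonicity, $b_t\ge-\sqrt{f_t(F^1)f_t(F^2)}$. Hence $\sum_t\mathbb E|b_t|\le\varepsilon N$, and the same holds for $b_t^2$ because $|b_t|\le2$.

Apply Lemma 11 to each $f_t$, and average using Jensen's inequality. We obtain letters $j(t)$ and functions $\zeta_t:\{0,\dots,d\}\to[0,1]$ such that
$$\sum_t\mathbb E\,|f_t(F)-\zeta_t(F_{j(t)})|\le\varepsilon N,\tag{9}$$
where $F_j$ denotes the symbol of $F$ at letter $j$.

*Step 2: Each left port depends on one port of that letter.* Call a letter *heavy* if it equals $j(t)$ for more than $\lambda^{-1/2}$ ports $t$. There are at most $\lambda^{1/2}N$ heavy letters.

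Couple $E$ with a superset $\tilde E$ that contains each left port independently with probability $2p$. This is possible because $2p(1-2p)^{d-1}\ge p$. Given $E$ and $\tilde E$, couple $F^1,F^2$ independently across letters as follows.

- At a heavy letter, make them equal.
- At any other letter in $j(\tilde E)$, give each pair $(i,i')$ of distinct nonzero symbols probability $q^2$. Give each $(i,0)$ and $(0,i)$ probability $q-(d-1)q^2$, and give $(0,0)$ the remainder.
- Elsewhere use the disjoint coupling.

Each $F^j$ has the correct law and is independent of $E$. The events that different letters lie in $j(\tilde E)$ are independent. For a letter that is not heavy, this event has probability at most $2p\lambda^{-1/2}\le\tau$. Hence $G$ is safe.

The set $F_0$ is the part of $F^1$ in heavy letters, so Lemma 10 applies. Together with (9), it gives $\sum_t\gamma_t\le\varepsilon N$, where
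$$\gamma_t=\mathbb E\big[\zeta_t(F^1_{j(t)})\,\zeta_t(F^2_{j(t)})\,\big|\,t\in E\big].$$

If $j(t)$ is heavy, every value of $\zeta_t$ is at most $\sqrt{\gamma_t}/q$. Otherwise, given $t\in E$, the pair $(0,0)$ and every pair of distinct symbols have probability at least $q^2$ at letter $j(t)$. In either case, all values of $\zeta_t$ are at most $\sqrt{\gamma_t}/q$, except possibly its value at one nonzero symbol.

Let $u(t)$ be the corresponding port of letter $j(t)$, chosen arbitrarily if there is no exception. The lemma follows from (4) and (9). ∎

## Appendix E: Proof of Lemma 13

Let $O=\{t\in E:u(t)\in F\}$, so that $\mathbb E|O|=pqN$. Lemma 12 gives $H(y_{E\setminus O}|\mathcal I)\le\varepsilon pN$. By Lemma 7,
$$H(y_O|\mathcal I,y_{E\setminus O})\ge(1-\varepsilon)pqN.$$

Given $E$, couple $F^1,F^2$ independently across letters as follows. For each port $i$ in $u(E)$, the pair $(i,i)$ has probability $q$. For each other port $i$, the pairs $(i,0)$ and $(0,i)$ each have probability $q$. The remaining probability goes to $(0,0)$.

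Then $G$ is safe, both experiments have the same set $O$, and $F_0=u(O)$. Apply Lemma 9 with $\mathcal K=(\Sigma,y_{\mathcal A\setminus O})$ and $a'=pqN$. It gives
$$(1-\varepsilon)pqN\le H\big(y_O\,\big|\,\mathcal I^1,\mathcal K,y_{F^1\setminus F_0}\big)\le\mathbb E\sum_{t\in E}\varphi_t\big(E_t,F^1\cap u(\mathcal A)\big).\tag{10}$$
By (3), the right side is at most $(1+\varepsilon)p\,(q|u(\mathcal A)|+\xi)$. Hence $|u(\mathcal A)|\ge(1-\varepsilon)N$. We may therefore choose a set $\mathcal A'$ of at least $(1-\varepsilon)N$ left ports on which $u$ is injective.

For a fixed set $B$, write
$$\mathcal V_t=\big(M_2,S,y_{-(B\cup\{t,u(t)\})}\big),\qquad \psi_t(B)=H(y_{u(t)}|\mathcal V_t).$$
By part 3 of Lemma 7, the middle term of (10) is at most
$$\xi+H\big(y_{F_0}\,\big|\,\mathcal I^1,\mathcal K,y_{F^1\setminus F_0}\big)\le\xi+pq\sum_t\mathbb E\,\psi_t\big(E\cup u(E)\big).$$
Here we used subadditivity, the monotonicity of $\psi_t$, and the independence of $E$ and $F^1$. By Markov's inequality, some realization $B$ of $E\cup u(E)$ satisfies
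$$|B|\le6pN,\qquad\sum_t\big(1-\psi_t(B)\big)\le\varepsilon N.\tag{11}$$
Fix this $B$. Remove from $\mathcal A'$ the at most $|B|$ ports for which $t$ or $u(t)$ lies in $B$.

Since $F$ is safe, $H(y_F|M_2,S,F,y_{-(F\cup B)})\le|B|+\xi$. The chain rule now gives
$$q\sum_{t\in\mathcal A'}\theta_t\le|B|+\xi,\qquad\text{where }\theta_t=H(y_{u(t)}|\mathcal V_t,y_t).\tag{12}$$

The best estimate of $y_{u(t)}$ from $(\mathcal V_t,y_t)$ has error probability at most $\theta_t/2$. Fix a value of $\mathcal V_t$, and let $e$ be the conditional error probability. The estimate is either constant, or $y_t$ plus a constant.

In the first case $y_{u(t)}$ has entropy at most $h(e)$. In the second case $y_t+y_{u(t)}$ does. In both cases, revealing $y_t+y_{u(t)}$ reduces the entropy of $y_{u(t)}$ by at most $h(e)$. Averaging over $\mathcal V_t$,
$$H(y_{u(t)}|\mathcal V_t,\ y_t+y_{u(t)})\ge\psi_t(B)-h(\theta_t/2).$$
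By (11) and (12), inequality (6) holds for all but $\varepsilon N$ ports of $\mathcal A'$. ∎

## Appendix F: Proof of Theorem 6

Call a left bundle *whole* if all its ports are sound and $u$ maps them onto one right bundle. The whole bundles are the edges of a bipartite multigraph on the sides, with left and right types given by the two bundles. We define two kinds of *violation*, each a set of at most $\kappa$ sound ports.

1. Two sound ports in one bundle, whose images lie in different bundles.
2. A set obtained from a copy of some $Q\in\mathcal Q$ in the multigraph, by choosing $w(e)$ ports from the bundle of each edge $e$.

For a violation $\mathcal T$, put $\nu_{\mathcal T}=\sum_{t\in\mathcal T}(e_t+e_{u(t)})$. Then $\nu_{\mathcal T}\in\Phi_s$ with probability at least $q^2\lambda^{3L}$. For the first kind, this needs a pair test together with two unit tests or one cross test. For the second kind, it needs the appropriate pattern test at each of the $|Q|$ sides.

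*Step 1: There are few violations.* Take a maximal family of $m$ violations, no two of which touch a common side. For a given $s$, let $\mathcal T_1,\dots,\mathcal T_b$ be those whose vectors lie in $\Phi_s$. Let $\Xi$ be the span of these vectors. Their supports are disjoint from one another and from $B$. Thus, for this $s$,
$$H(y|M_2,S,y+\Phi_s)\ge H(y|M_2,S,y+\Xi)\ge H\big(y\,\big|\,M_2,S,y+\Xi+\mathbb F_2^B\big)-|B|.$$
The last coset is specified by three pieces of data:

- the values of $y$ outside $B$ and outside the supports;
- the sums $y_t+y_{u(t)}$, for $t\in\bigcup_i\mathcal T_i$;
- for each $i$, a further $|\mathcal T_i|-1$ parities of the bits $y_{u(t)}$, $t\in\mathcal T_i$.

Condition on $M_2,S$ and the first two pieces. By (6) and the chain rule, the bits $y_{u(t)}$ have joint entropy at least $\sum_i|\mathcal T_i|\,(1-1/(2\kappa))$. After the parities are revealed, at least $b/2$ bits remain. Averaging over $s$ and applying Lemma 7,
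$$\xi\ge\tfrac12\,mq^2\lambda^{3L}-|B|.$$
Since $|B|+\xi\le C\lambda^{4L}n$, we have $m\le C\lambda^Ln$. Each side is touched by at most $C$ violations, so there are at most $\varepsilon n$ violations in all.

*Step 2: Construction of the graph.* A bundle of sound ports that is not whole contains a violation of the first kind, since $u$ is injective on sound ports. So all but $\varepsilon n$ left bundles are whole. An edge with different left and right types gives a violation of the second kind, so there are at most $\varepsilon n$ such edges.

For each type $g$, the remaining edges define an injective partial map on $[n]$, undefined at no more than $\varepsilon n$ letters. Extend it to a permutation $\pi_g$, and put
$$\sigma_g=\pi_0^{-1}\pi_g,\qquad g=1,\dots,r.$$

A copy of a member of $\mathcal P$ in this Schreier graph gives a copy of the corresponding member of $\mathcal Q$ in the bipartite graph of the $\pi_g$. This copy either uses one of the $\varepsilon n$ added edges or yields a violation. Each added edge and each violation accounts for at most $C$ copies. Hence at most $\varepsilon n$ vertices lie in copies of members of $\mathcal P$. ∎
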